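\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\rist}{\operatorname{rist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sq}{\operatorname{Sq}}
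\newcommand{\Adj}{\operatorname{Adj}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\del}{\mathsf d}
\newcommand{\acc}{\mathsf s}

\title{On property (T) for branch groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a branch group with Kazhdan's property~(T). It is generated by a finite automaton and is isomorphic to its own wreath product with an alternating group. Moreover, every countable residually finite group embeds in a branch group with property~(T).

We also exhibit an infinite amenable group and a Kazhdan group, both finitely generated and residually finite, with isomorphic profinite completions, and we show that random reversible circuits on $n$ bits have spectral gap of order exactly $1/n$.
\end{abstract}

\section{Introduction}

A group $G$ of automorphisms of a locally finite rooted tree is a \emph{branch group} if it is transitive on every level and, for every $m$, the subgroup $\prod_{|v|=m}\rist_G(v)$ has finite index in $G$. Here $\rist_G(v)$ consists of the elements that move only vertices below $v$. Branch groups form one of the three basic classes of just infinite groups, the other two being built from simple and from hereditarily just infinite groups \cite{Gri00}. The latter two classes both contain groups with Kazhdan's property~(T).

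Whether a branch group can have property~(T) is a long-standing question; see \cite{BGS03,DG08} for the background. The classical examples do not have it. Many of them are amenable. A contracting self-similar branch group has infinite orbits of polynomial growth on the boundary of the tree \cite{Nek05}, and these carry almost invariant vectors. On the positive side, T.~Delzant and R.~Grigorchuk determined which finitely generated branch groups have Serre's property (FA) \cite{DG08}, and E.~Rozenman, A.~Shalev and A.~Wigderson turned iterated wreath products of alternating groups into Cayley expanders \cite{RSW06}. To our knowledge, no branch group with property~(T) was known.

\smallskip
We approach property~(T) through the Laplacian. Let $G$ be generated by a finite set $S$ and let
\[
 \Delta=\sum_{s\in S}c_s(1-s)^*(1-s)\in\R G
\]
with positive weights $c_s$. Then $G$ has property~(T) if and only if there is $\lambda>0$ such that $\Delta\geqslant\lambda$ in every unitary representation without non-zero invariant vectors. Equivalently, $\Delta^2\geqslant\lambda\Delta$ in every unitary representation; see \cite{Oza16}.

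\medskip
We answer the question as follows.

\begin{theorem}\label{thm:main}
Let $n\geqslant 4\cdot10^7$ and $X=\F_2^{\,n}$. There is a group $G$ of automorphisms of the rooted tree $X^*$, generated by a finite automaton, which has property~\textup{(T)} and satisfies
\[
 G=G\wr_X\Alt(X).
\]
In particular, $G$ is a branch group.
\end{theorem}

Subgroups of branch groups are residually finite. Property~(T) imposes no further restriction on countable subgroups.

\begin{theorem}\label{thm:embedding}
Every countable residually finite group embeds in a branch group with property~\textup{(T)}.
\end{theorem}
\noindent Without property~(T), such embeddings were studied by S.~Kionke and E.~Schesler \cite{KS-real}.

\medskip
Both theorems are proved in Section~\ref{sec:appl}. The generators of the group in Theorem~\ref{thm:main} are easy to write down. A boundary point of $X^*$ is an $n$-tuple $(x_1,\dots,x_n)$ of binary sequences. A generator adds to one sequence $x_i$ one of the following, where $i,j,k$ are distinct:
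\[
 (1,0,0,\dots),\qquad x_j,\qquad x_jx_k,\qquad \del x_j,\qquad \acc x_j .
\]
The product is taken digit by digit, $\del$ delays a sequence by one step, and $\acc$ replaces it by the sequence of its partial sums.

\smallskip
Our method comes from the work of M.~Kaluba, D.~Kielak and P.~Nowak on $\Aut(F_n)$ and $\SL_n(\Z)$ \cite{KKN21}. They write the Laplacian as a symmetrised sum of local Laplacians, and split its square according to whether two local terms coincide, are adjacent, or are opposite. Opposite terms commute and contribute sums of squares. For large $n$ they outnumber the adjacent ones by a factor of order $n$.

We apply this splitting to the non-linear generators, and evaluate it on vectors fixed by the linear group $\SL_n(\Z)$. On such vectors the opposite terms alone dominate the Laplacian, because of one relation between sixteen commuting conjugates of a generator. The adjacent terms are then an error of order $1/n$. So is the error made by projecting back to the fixed vectors, since the spectral gap of $\SL_n(\Z)$ found in \cite{KKN21} grows linearly with $n$. That gap is our only computer-assisted input. The outcome is Theorem~\ref{thm:criterion}, which gives property~(T) for groups generated by arbitrary quadratic operations on an arbitrary abelian group.

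There are further applications. The group of Theorem~\ref{thm:main} has the same profinite completion as an amenable group (Corollary~\ref{cor:profinite}). Previously, M.~Aka had shown that property~(T) is not a profinite invariant \cite{Aka12}, and Kionke and Schesler had done the same for amenability \cite{KS-amen} and had paired amenable groups with groups having property~$(\tau)$ \cite{KS-tel}. We also obtain large Kazhdan groups of polynomial automorphisms over $\Z$, and the order of magnitude of the spectral gap of random reversible circuits.

The results closest to Theorem~\ref{thm:criterion} are due to P.-E.~Caprace and M.~Kassabov \cite{CK23} and to L.~Bartholdi and Kassabov \cite{BK23}. Building on the treatment of $\EL_n(R)$ by M.~Ershov and A.~Jaikin-Zapirain \cite{EJ10}, they prove property~(T) for groups of tame automorphisms of polynomial rings and of free algebras over operads. Their method requires small primes to be invertible, whereas we work over $\F_2$ and $\Z$. It is plausible that a variant of Theorem~\ref{thm:main} in large characteristic can be obtained by combining \cite{BK23} with the construction of Section~\ref{sec:branch}. A different large-rank criterion, for generators attached to pairs of coordinates, was recently derived from an argument of M.~Nitsche by R.~Sauer and E.~Schesler \cite{SS26}. It uses ultralimits and gives no explicit rank.

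\section{Groups of gates}

Throughout, $A$ is an abelian group and $n\geqslant16$. We write elements of $A^n$ as $x=(x_1,\dots,x_n)$ and call the coordinates \emph{registers}. The group $\SL_n(\Z)$ acts on $A^n=\Z^n\otimes A$, and the elementary matrix $E_{ij}$ adds $x_j$ to $x_i$.

\paragraph{Operations and gates}
A map $f\colon A^2\to A$ is \emph{quadratic} if its third differences vanish, that is, if
\[
 \sum_{\varepsilon\in\{0,1\}^3}(-1)^{|\varepsilon|}f(w_0+\varepsilon_1w_1+\varepsilon_2w_2+\varepsilon_3w_3)=0
\]
for all $w_0,\dots,w_3\in A^2$. Here $|\varepsilon|=\sum_k\varepsilon_k$. Constant maps, additive maps of the first variable and biadditive maps are quadratic. We call maps of these three kinds \emph{basic}.

If $p\colon A^n\to A$ does not depend on $x_i$, we denote by $T_i(p)$ the permutation of $A^n$ that adds $p(x)$ to $x_i$ and leaves the other registers alone. By a \emph{triple} we mean an ordered triple of distinct elements of $\{1,\dots,n\}$.

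\begin{dfn}
Let $\cF$ be a finite non-empty set of quadratic maps $A^2\to A$. For $f\in\cF$ and a triple $\tau=(i,j,k)$, the permutation
\[
 f_\tau=T_i\big(f(x_j,x_k)\big)
\]
is called a \emph{gate}. We let $\Gamma_n=\Gamma_n(A,\cF)$ be the group of permutations of $A^n$ generated by the $E_{ij}$ and all the gates.
\end{dfn}

Gates on disjoint triples commute, and $E_{ab}$ commutes with $f_\tau$ if neither $a$ nor $b$ occurs in $\tau$.

\paragraph{Conjugates of a gate}
A \emph{frame} is a tuple $\theta=(v,\varphi,\psi)$ with $v\in\Z^n$, $\varphi,\psi\in(\Z^n)^*$ and $\varphi(v)=\psi(v)=0$. It defines a permutation
\[
 f_\theta(x)=x+v\otimes f(\varphi x,\psi x)
\]
of $A^n$, whose inverse is given by the frame $(-v,\varphi,\psi)$. The gate $f_{(i,j,k)}$ corresponds to the frame $(e_i,e_j^*,e_k^*)$. For $\gamma\in\SL_n(\Z)$ we have
\[
 \gamma f_{(v,\varphi,\psi)}\gamma^{-1}=f_{(\gamma v,\varphi\gamma^{-1},\psi\gamma^{-1})}.
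\]
Permutation matrices, with the determinant corrected by a sign in an unused register, show that all the gates $f_\tau$ are conjugate under $\SL_n(\Z)$. Likewise, all pairs $(f_\tau,f_{\tau'})$ with $\tau,\tau'$ disjoint are simultaneously conjugate. We call a pair of elements of $\Gamma_n$ \emph{$f$-opposite} if it is simultaneously conjugate under $\SL_n(\Z)$ to these pairs.

The next lemma uses the configuration familiar from low-degree testing \cite{AKKLR05}: the vertices of a parallelepiped are pairwise independent, and yet the values of a polynomial on them satisfy a linear relation.

\begin{lem}\label{lem:sixteen}
For every $f\in\cF$ there are commuting elements $g_1,\dots,g_{16}\in\Gamma_n$ such that $g_1\cdots g_{16}=1$, and such that both $(g_i,g_j)$ and $(g_i,g_j^{-1})$ are $f$-opposite whenever $i\neq j$.
\end{lem}
\begin{proof}
For $\varepsilon\in\{0,1\}^4$ put
\[
 v_\varepsilon=(-1)^{|\varepsilon|}\Big(e_5+\sum_{k=1}^4\varepsilon_ke_k\Big),\quad
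 \varphi_\varepsilon=e_{10}^*+\sum_{k=1}^4\varepsilon_ke^*_{5+k},\quad
 \psi_\varepsilon=e_{15}^*+\sum_{k=1}^4\varepsilon_ke^*_{10+k},
\]
and let $g_\varepsilon=f_{(v_\varepsilon,\varphi_\varepsilon,\psi_\varepsilon)}$. These sixteen maps change only the registers $1,\dots,5$, by amounts depending only on the registers $6,\dots,15$. Hence they commute.

Fix $x\in A^n$. The point $w_\varepsilon=(\varphi_\varepsilon x,\psi_\varepsilon x)\in A^2$ is an affine function of $\varepsilon$. The product of the $g_\varepsilon$ adds $\sum_\varepsilon(-1)^{|\varepsilon|}f(w_\varepsilon)$ to $x_5$. For $k\leqslant4$ it adds $\sum_{\varepsilon:\,\varepsilon_k=1}(-1)^{|\varepsilon|}f(w_\varepsilon)$ to $x_k$. These are, up to sign, a fourth and a third difference of $f$, so they vanish.

Let $\varepsilon\neq\varepsilon'$, say $\varepsilon_k\neq\varepsilon'_k$. The minor of $(v_\varepsilon,\pm v_{\varepsilon'})$ in the coordinates $k$ and $5$ is $\pm1$, so this pair extends to a basis of $\langle e_1,\dots,e_5\rangle$. The same holds for $(\varphi_\varepsilon,\varphi_{\varepsilon'})$ and $(\psi_\varepsilon,\psi_{\varepsilon'})$ in their blocks of five coordinates. Therefore a block diagonal matrix in $\GL_5(\Z)^3$, with its determinant corrected in the sixteenth register, conjugates $(g_\varepsilon,g_{\varepsilon'}^{\pm1})$ to $(f_{(1,6,11)},f_{(2,7,12)})$. In particular each $g_\varepsilon$ lies in $\Gamma_n$.
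\end{proof}

\paragraph{Computing with gates}
For $J\subseteq\{1,\dots,n\}$, let $\cT(J)$ be the smallest additive group of maps $A^n\to A$ that contains the projections $x_j$ for $j\in J$, and contains $f(p,q)$ whenever $f\in\cF$ and $p,q\in\cT(J)$. We call its elements \emph{terms}. The following is the three-register trick of M.~Ben-Or and R.~Cleve \cite{BC92}.

\begin{lem}\label{lem:terms}
Suppose that every $f\in\cF$ is basic, and let $|J|\leqslant n-3$. Then $T_i(p)\in\Gamma_n$ for all $p\in\cT(J)$ and all $i\notin J$.
\end{lem}
\begin{proof}
The terms $p$ for which the conclusion holds for every $i\notin J$ form an additive group containing the projections. Let $p,q$ be two such terms, let $f\in\cF$ and let $i\notin J$. Choose $k,l\notin J$ so that $(i,k,l)$ is a triple. Conjugating $f_{(i,k,l)}$ by $T_k(ap)T_l(bq)$, we find that
\[
 T_i\big(f(x_k+ap,\,x_l+bq)\big)\in\Gamma_n\qquad(a,b\in\{0,1\}).
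\]
If $f$ is biadditive, the alternating product of these four elements is $T_i(f(p,q))$. If $f$ is an additive map of the first variable, the quotient of the elements with $(a,b)=(1,0)$ and $(0,0)$ is $T_i(f(p,q))$. If $f$ is constant, $T_i(f(p,q))$ is a gate.
\end{proof}

\begin{lem}\label{lem:perfect}
The group $\Gamma_n$ is perfect.
\end{lem}
\begin{proof}
Each generator has the form $T_i(p)$, where $p$ depends on at most two registers. If $l\neq i$ is another register, then $T_l(p)$ is also a generator, and $T_i(p)$ is a commutator of $E_{il}^{\pm1}$ and $T_l(p)^{\pm1}$.
\end{proof}

\section{Squaring the Laplacian of the gates}

\paragraph{The setting}
We keep $A$, $\cF$ and $n$ as above, and write $r=|\cF|$. We fix a unitary representation of $\Gamma_n$ on a Hilbert space $\cH$, and use the same symbol for an element of $\R\Gamma_n$ and the operator it defines. Through its action on $A^n$, the group $\SL_n(\Z)$ also acts on $\cH$. Let $Q$ be the orthogonal projection onto the subspace of vectors fixed by $\SL_n(\Z)$.

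\paragraph{The two Laplacians}
The linear generators contribute
\[
 \Delta_n=\sum_{a\neq b}(1-E_{ab})^*(1-E_{ab}).
\]

\begin{thm}[{\cite[Sections 4.1 and 5.1]{KKN21}}]\label{thm:KKN}
For every $n\geqslant3$, the element $\Delta_n^2-0.157999\,(n-2)\Delta_n$ is a sum of squares in $\R\SL_n(\Z)$.
\end{thm}

The kernel of $\Delta_n$ is $Q\cH$. Thus for every $\zeta\in\cH$ we have
\begin{equation}\label{eq:gap}
 \langle\Delta_n\zeta,\zeta\rangle\geqslant0.15\,(n-2)\,\|(1-Q)\zeta\|^2 .
\end{equation}

\begin{dfn}
Let $N=n(n-1)(n-2)$ be the number of triples. The Laplacian of a triple $\tau$ and its symmetrisation are
\[
 \Delta_\tau=\sum_{f\in\cF}(1-f_\tau)^*(1-f_\tau),\qquad Y=\frac1N\sum_\tau\Delta_\tau .
\]
\end{dfn}

We have $0\leqslant\Delta_\tau\leqslant4r$ and $0\leqslant Y\leqslant4r$. If $\xi\in Q\cH$, then $\langle\Delta_\tau\xi,\xi\rangle$ does not depend on $\tau$, because the gates $f_\tau$ are conjugate under $\SL_n(\Z)$. It therefore equals $\langle Y\xi,\xi\rangle$, and
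\begin{equation}\label{eq:local}
 \|\Delta_\tau\xi\|^2\leqslant4r\,\langle Y\xi,\xi\rangle\qquad(\xi\in Q\cH).
\end{equation}

\subsubsection*{Splitting $Y^2$}

Two triples are \emph{opposite} if they have no entry in common, and \emph{adjacent} if they are neither opposite nor equal. Following \cite{KKN21}, we write
\begin{equation}\label{eq:split}
 N^2Y^2=\Sq+\Adj+\Op,
\end{equation}
where the three summands collect the products $\Delta_\tau\Delta_{\tau'}$ over the ordered pairs of equal, adjacent and opposite triples, respectively. Clearly $\Sq\geqslant0$.

A given index occurs in $3N/n$ triples. Hence all but at most $9N/n$ triples are opposite to a given one.

\begin{lem}\label{lem:adj}
For $\xi\in Q\cH$ we have
\[
 \langle\Adj\,\xi,\xi\rangle\geqslant-\frac{36r}{n}\,N^2\langle Y\xi,\xi\rangle .
\]
\end{lem}
\begin{proof}
There are at most $9N^2/n$ adjacent pairs. By \eqref{eq:local} and the Cauchy--Schwarz inequality, each contributes at most $4r\langle Y\xi,\xi\rangle$ in absolute value.
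\end{proof}

The element $\Op$ is a sum of squares, as in \cite{KKN21}. On $Q\cH$ it is moreover bounded below in terms of $Y$. This rests on the following estimate.

\begin{lem}\label{lem:key}
Let $\xi\in Q\cH$, let $f\in\cF$, and let $\tau,\tau'$ be opposite triples. Then
\[
 \|(1-f_\tau)\xi\|^2\leqslant900\,\|(1-f_\tau)(1-f_{\tau'})\xi\|^2 .
\]
\end{lem}
\begin{proof}
For $g\in\Gamma_n$ write $\mathcal E(g)=\|(1-g)\xi\|^2$. If $g$ and $h$ commute, expanding the product $(2-g-g^{-1})(2-h-h^{-1})$ gives
\begin{equation}\label{eq:expand}
 \|(1-g)(1-h)\xi\|^2=2\mathcal E(g)+2\mathcal E(h)-\mathcal E(gh)-\mathcal E(gh^{-1}).
\end{equation}
Put
\[
 e=\mathcal E(f_\tau),\qquad e'=\mathcal E(f_\tau f_{\tau'}),\qquad \eta=\|(1-f_\tau)(1-f_{\tau'})\xi\|^2 .
\]
Take $g_1,\dots,g_{16}$ from Lemma~\ref{lem:sixteen} and set $b_i=(g_i-1)\xi$. Since $\xi$ is fixed by $\SL_n(\Z)$, for $i\neq j$ we have
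\[
 \|b_i\|^2=e,\qquad\mathcal E(g_ig_j)=\mathcal E(g_ig_j^{-1})=e',\qquad\|(1-g_j)b_i\|^2=\eta .
\]
By \eqref{eq:expand}, $\eta=4e-2e'$. Also $\|b_i-b_j\|^2=\mathcal E(g_ig_j^{-1})=e'$, and so
\[
 \operatorname{Re}\langle b_i,b_j\rangle=e-\frac{e'}2=\frac\eta4\geqslant0 .
\]
It follows that $\|\sum_ib_i\|^2\geqslant16e$.

On the other hand, $\sum_ig_1\cdots g_{i-1}b_i=(g_1\cdots g_{16}-1)\xi=0$. Hence
\[
 \Big\|\sum_ib_i\Big\|=\Big\|\sum_i(1-g_1\cdots g_{i-1})b_i\Big\|
 \leqslant\sum_i\sum_{j<i}\|(1-g_j)b_i\|=120\sqrt\eta .
\]
Thus $16e\leqslant14400\,\eta$.
\end{proof}

\begin{cor}\label{cor:op}
For $\xi\in Q\cH$ we have
\[
 \langle\Op\,\xi,\xi\rangle\geqslant\frac1{900}\Big(1-\frac9n\Big)N^2\langle Y\xi,\xi\rangle .
\]
\end{cor}
\begin{proof}
If $\tau$ and $\tau'$ are opposite, their gates commute, and therefore
\[
 \langle\Delta_\tau\Delta_{\tau'}\xi,\xi\rangle=\sum_{f,f'\in\cF}\|(1-f_\tau)(1-f'_{\tau'})\xi\|^2 .
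\]
We keep only the summands with $f=f'$. By Lemma~\ref{lem:key}, their sum is at least $\frac1{900}\langle\Delta_\tau\xi,\xi\rangle=\frac1{900}\langle Y\xi,\xi\rangle$. There are at least $(1-9/n)N^2$ opposite pairs.
\end{proof}

\section{Deducing property (T)}

\subsection{Compressing to the fixed vectors}

The previous section bounds $\|Y\xi\|$ from below for $\xi\in Q\cH$. To obtain an inequality for the single operator $QYQ$, we need to know that $Y\xi$ is close to $Q\cH$. This is another count of adjacent and opposite terms.

\begin{lem}\label{lem:leak}
Let $n\geqslant50$. For $\xi\in Q\cH$ we have
\[
 \|(1-Q)Y\xi\|^2\leqslant\frac{4000\,r}{n}\,\langle Y\xi,\xi\rangle .
\]
\end{lem}
\begin{proof}
If neither $a$ nor $b$ occurs in $\tau$, then $E_{ab}$ commutes with $\Delta_\tau$ and so fixes $\Delta_\tau\xi$. At most $6N/n$ triples remain. By \eqref{eq:local},
\[
 \|(1-E_{ab})Y\xi\|\leqslant\frac6n\cdot2\sqrt{4r\langle Y\xi,\xi\rangle}=\frac{24}n\sqrt{r\langle Y\xi,\xi\rangle}.
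\]
Squaring and summing over the $n(n-1)$ pairs $(a,b)$, we obtain
\[
 \langle\Delta_nY\xi,Y\xi\rangle\leqslant576\,r\langle Y\xi,\xi\rangle .
\]
Now apply \eqref{eq:gap} with $\zeta=Y\xi$, and note that $3840/(n-2)\leqslant4000/n$.
\end{proof}

\begin{prop}\label{prop:compressed}
Let $n\geqslant10^7r$, and let $D$ be the operator $QYQ$ on $Q\cH$. Then
\[
 D^2\geqslant\frac1{1500}\,D .
\]
\end{prop}
\begin{proof}
Let $\xi\in Q\cH$. By \eqref{eq:split}, Lemma~\ref{lem:adj}, Corollary~\ref{cor:op} and Lemma~\ref{lem:leak},
\begin{align*}
 \langle D^2\xi,\xi\rangle&=\|Y\xi\|^2-\|(1-Q)Y\xi\|^2\\
 &\geqslant\Big(\frac1{900}\Big(1-\frac9n\Big)-\frac{36r}n-\frac{4000r}n\Big)\langle D\xi,\xi\rangle .
\end{align*}
The coefficient is at least $0.00111-0.00041=0.0007$.
\end{proof}

\subsection{The spectral gap}

\begin{thm}\label{thm:criterion}
Let $A$ be an abelian group, let $\cF$ be a set of $r\geqslant1$ quadratic maps $A^2\to A$, and let $n\geqslant10^7r$. Then $\Gamma_n(A,\cF)$ has property~\textup{(T)}. More precisely, in every unitary representation without non-zero invariant vectors,
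\[
 \frac{\Delta_n}{n(n-1)}+Y\geqslant\frac1{10^5\,rn}.
\]
\end{thm}
\begin{proof}
A vector in the kernel of $D$ is fixed by $\SL_n(\Z)$ and by all gates, so it is zero. By Proposition~\ref{prop:compressed} and the spectral theorem, $D\geqslant1/1500$.

Let $\zeta\in\cH$, and write $\xi=Q\zeta$, $\xi'=\zeta-\xi$ and $L=\Delta_n/(n(n-1))$. By \eqref{eq:gap} we have $\|\xi'\|^2\leqslant7n\langle L\zeta,\zeta\rangle$. Since $0\leqslant Y\leqslant4r$, we also have
\[
 \|\xi\|^2\leqslant1500\langle Y\xi,\xi\rangle\leqslant3000\langle Y\zeta,\zeta\rangle+12000\,r\|\xi'\|^2 .
\]
Adding these estimates gives
\[
 \|\zeta\|^2\leqslant3000\langle Y\zeta,\zeta\rangle+7n(12000r+1)\langle L\zeta,\zeta\rangle\leqslant10^5rn\,\langle(L+Y)\zeta,\zeta\rangle .\qedhere
\]
\end{proof}

\begin{rmk}[Kazhdan constants]
If all the generators move a unit vector $\zeta$ by at most $\kappa$, then $\langle(L+Y)\zeta,\zeta\rangle\leqslant(r+1)\kappa^2$. Hence the Kazhdan constant of $\Gamma_n$ with respect to the elementary matrices and the gates is at least $\big(10^5r(r+1)n\big)^{-1/2}$. We have not tried to optimise the numerical constants.
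\end{rmk}

\section{Applications}\label{sec:appl}

We will use the following classical fact.

\begin{thm}[\cite{SPMH03}; see also \cite{CG75}]\label{thm:toffoli}
For $k\geqslant4$, the permutations $T_a(1)$, $T_a(x_b)$ and $T_a(x_bx_c)$ of $\F_2^{\,k}$, with $a,b,c$ distinct, generate $\Alt(\F_2^{\,k})$.
\end{thm}

\subsection{Property (T) for branch groups}\label{sec:branch}

\paragraph{The construction}
Let $\Lambda$ be a group with a finite symmetric generating set $\Sigma$, which may be empty. Let $\Omega_0,\Omega_1,\dots$ be finite transitive $\Lambda$-sets with base points $o_m\in\Omega_m$. Let $\Omega$ be their disjoint union, and let $A=\F_2^{\,\Omega}$ be the group of all functions $\Omega\to\F_2$. We take for $\cF$ the following $|\Sigma|+4$ basic maps:
\begin{itemize}
\item the constant $\delta$, the indicator function of $o_0$;
\item the pointwise product $xy$;
\item the translations $(\lambda x)(\omega)=x(\lambda^{-1}\omega)$ for $\lambda\in\Sigma$;
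\item the delay $\del$, where $(\del x)(o_{m+1})=x(o_m)$ for $m\geqslant0$, and $\del x$ vanishes at all other points;
\item the accumulator $\acc$, where $(\acc x)(\omega)=x(o_0)+\dots+x(o_m)$ for $\omega\in\Omega_m$.
\end{itemize}
Put $G=\Gamma_n(A,\cF)$ and $X_m=(\F_2^{\,\Omega_m})^n$, so that $A^n=\prod_mX_m$. For each of these operations, the restriction of the output to $\Omega_m$ depends only on the restrictions of the inputs to $\Omega_0\cup\dots\cup\Omega_m$. The generators of $G$ are involutions. Hence $G$ acts faithfully on the rooted tree whose $m$th level is $X_0\times\dots\times X_{m-1}$, and $A^n$ is the boundary of this tree.

We write $G^{(m)}$ for the group obtained in the same way from $\Omega_m,\Omega_{m+1},\dots$, with the same $\Lambda$, $\Sigma$ and $n$. We split a point $x\in A^n$ as $(a,x')$, where $a\in X_0$ and $x'\in\prod_{m\geqslant1}X_m$. The wreath product $G^{(1)}\wr_{X_0}\Alt(X_0)$ consists of the maps
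\[
 (a,x')\mapsto(\pi a,\,g_ax'),\qquad\pi\in\Alt(X_0),\ g_a\in G^{(1)} .
\]
The elements $g_a$ are the \emph{sections} of such a map, and the map is \emph{rooted} if all its sections are trivial.

\begin{prop}\label{prop:wreath}
We have $G=G^{(1)}\wr_{X_0}\Alt(X_0)$.
\end{prop}
\begin{proof}
We mark the operations defining $G^{(1)}$ with primes.

We first show that the generators of $G$ lie in the wreath product. Each of them ignores some register, and therefore acts on $X_0$ by an even permutation. The elementary matrices and the gates of the product and of the translations act on $a$ and $x'$ separately, by the same formulae. The gates of $\delta$ do not change $x'$. Outside $\Omega_0$ we have
\begin{equation}\label{eq:sections}
 \del x_j=\del'x_j'+a_j(o_0)\,\delta',\qquad\acc x_j=\acc'x_j'+a_j(o_0)\,\acc'\delta' .
\end{equation}
By Lemma~\ref{lem:terms}, all sections of all generators lie in $G^{(1)}$.

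Next we show that $G$ contains the rooted copy of $\Alt(X_0)$. Regard $a\in X_0$ as the list of bits $a_i(\omega)$, with $1\leqslant i\leqslant n$ and $\omega\in\Omega_0$. As $\Lambda$ is transitive on $\Omega_0$, the indicator function $\delta_\omega$ of each $\omega\in\Omega_0$ is a term. So are $\delta_\omega\cdot(\lambda x_j)$ and $\delta_\omega\cdot(\lambda x_j)(\lambda'x_k)$ for all $\lambda,\lambda'\in\Lambda$. By Lemma~\ref{lem:terms}, $G$ contains the rooted maps that add to a bit $a_i(\omega)$ one of
\[
 1,\qquad a_j(\omega'),\qquad a_j(\omega')a_k(\omega''),
\]
where $(i,j,k)$ is a triple and $\omega,\omega',\omega''\in\Omega_0$ are arbitrary. Commutators of maps of the second kind give the transvections between two bits of one register. Thus the maps of the second kind generate $\GL(X_0)$, which includes all permutations of the bits. Theorem~\ref{thm:toffoli} now yields $\Alt(X_0)$.

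It remains to produce the sections. For $U\subseteq X_0$ and $g\in G^{(1)}$, let $g_U$ be the map that fixes $X_0$, has section $g$ at the letters in $U$, and has trivial sections elsewhere. The term $\acc\delta$ is the constant function $1$, so
\[
 \mu=\acc\delta+\sum_{\omega\in\Omega_0}\delta_\omega
\]
is the indicator function of $\Omega\setminus\Omega_0$. Let $g=T_i(p')$ be a generator of $G^{(1)}$. Extended by zero to $\Omega_0$, the function $p'(x')$ becomes a term $p(x)$ in at most two registers. Indeed, $p$ is one of
\[
 \del\delta,\quad\mu x_j,\quad\mu x_jx_k,\quad\lambda(\mu x_j),\quad\del(\mu x_j),\quad\acc(\mu x_j).
\]
Choose $l\neq i$. The term $\acc(\delta x_l)$ is the constant function with value $a_l(o_0)$. By Lemma~\ref{lem:terms},
\[
 g_U=T_i\big(\acc(\delta x_l)\,p\big)\in G,\qquad\text{where }U=\{a\in X_0\mid a_l(o_0)=1\}.
\]
Conjugating by rooted elements, we get $g_U\in G$ for every $U$ with $|U|=|X_0|/2$. Since $g\mapsto g_U$ is a homomorphism, this holds for all $g\in G^{(1)}$.

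Given $a\in X_0$, choose two such sets $U,W$ with $U\cap W=\{a\}$. Then
\[
 [g_U,h_W]=[g,h]_{\{a\}}\qquad(g,h\in G^{(1)}).
\]
The group $G^{(1)}$ is perfect by Lemma~\ref{lem:perfect}. Hence $g_{\{a\}}\in G$ for all $g\in G^{(1)}$ and all $a\in X_0$, and the proof is complete.
\end{proof}

The commutator argument at the end of this proof is of the kind used by P.~M.~Neumann to construct groups isomorphic to their own wreath products \cite{Neu86}.

\begin{thm}\label{thm:branch}
If $n\geqslant10^7(|\Sigma|+4)$, then $G$ is a branch group with property~\textup{(T)}.
\end{thm}
\begin{proof}
Property~(T) follows from Theorem~\ref{thm:criterion}. Apply Proposition~\ref{prop:wreath} to $G,G^{(1)},\dots,G^{(m-1)}$. We find that $G$ induces on the $m$th level the iterated wreath product of $\Alt(X_0),\dots,\Alt(X_{m-1})$, which is transitive. We also find that the stabiliser $\St_G(m)$ of that level is the full product of copies of $G^{(m)}$, one below each vertex. Hence $\prod_{|v|=m}\rist_G(v)=\St_G(m)$, which has finite index.
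\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda$ be trivial, let $\Sigma$ be empty, and let each $\Omega_m$ be a point. Then $X_m=X$ and $G^{(1)}=G$, so Proposition~\ref{prop:wreath} gives $G=G\wr_X\Alt(X)$. Property~(T) holds by Theorem~\ref{thm:branch}. By \eqref{eq:sections}, the generators together with the identity and the elements $T_i(\del x_j+\delta)$ and $T_i(\acc x_j+\acc\delta)$ form a finite subset of $G$ closed under taking sections. This subset is a finite automaton generating $G$.
\end{proof}

\subsection{Subgroups and finite quotients}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
Every countable residually finite group embeds in a two-generator residually finite group, by a theorem of J.~S.~Wilson \cite{Wil80}. So let $H=\langle h_1,h_2\rangle$ be residually finite, and let $H_0,H_1,\dots$ be finite quotients of $H$ that separate its elements.

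We first place $H$ inside a commutator subgroup, in the manner of B.~H.~and H.~Neumann \cite{NN59}. Put $\Omega_m=H_m\times\Z/|H_m|\Z$. Let $\Lambda$ be the group of permutations of $\Omega=\bigsqcup_m\Omega_m$ generated by
\[
 z(y,i)=(y,i+1),\qquad u_k(y,i)=(h_k^{\,i}y,\,i)\quad(k=1,2).
\]
The commutator $u_kzu_k^{-1}z^{-1}$ is the map $(y,i)\mapsto(h_ky,i)$. Hence $H$ embeds in $[\Lambda,\Lambda]$, and $\Lambda$ is transitive on every $\Omega_m$. Take $\Sigma=\{z^{\pm1},u_1^{\pm1},u_2^{\pm1}\}$ and $n=10^8$. The resulting group $G$ is a branch group with property~(T), by Theorem~\ref{thm:branch}.

By Lemma~\ref{lem:terms}, $G$ contains $T_i(\lambda x_j)$ for all $\lambda\in\Lambda$ and $i\neq j$. By Whitehead's lemma, it therefore contains the maps $\diag(\lambda,\lambda^{-1},1)$ and $\diag(\lambda,1,\lambda^{-1})$ acting on the first three registers. Since
\[
 \big[\diag(\lambda,\lambda^{-1},1),\ \diag(\nu,1,\nu^{-1})\big]=\diag([\lambda,\nu],1,1),
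\]
and since $\Lambda$ acts faithfully on $A$, the map $c\mapsto\diag(c,1,1)$ embeds $[\Lambda,\Lambda]$ in $G$.
\end{proof}

The finite quotients of the group in Theorem~\ref{thm:main} are identified by a standard argument, going back to \cite{Neu86}.

\begin{lem}\label{lem:csp}
Let $|X|\geqslant5$, and let $M$ be a perfect group of automorphisms of $X^*$ with $M=M\wr_X\Alt(X)$. Then every non-trivial normal subgroup of $M$ contains $\St_M(m)$ for some $m$. In particular, $M$ is just infinite, and its profinite completion is the infinitely iterated wreath product of $\Alt(X)$.
\end{lem}
\begin{proof}
Let $K$ be normal in $M$, and let $g\in K$ move a vertex $v$ on level $m$. For $a,b\in\rist_M(v)$, the element $c=a\cdot ga^{-1}g^{-1}$ lies in $K$. Its second factor is supported below $gv$, so $[a,b]=[c,b]\in K$. The group $\rist_M(v)\cong M$ is perfect, and is thus contained in $K$. By transitivity, $K$ contains $\prod_{|w|=m}\rist_M(w)=\St_M(m)$. Finally, $M/\St_M(m)$ is the $m$-fold iterated wreath product of $\Alt(X)$.
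\end{proof}

\begin{cor}\label{cor:profinite}
There are infinite, finitely generated, residually finite groups $M$ and $G$ with isomorphic profinite completions, such that $M$ is amenable and $G$ has property~\textup{(T)}.
\end{cor}
\begin{proof}
Let $G$ and $X$ be as in Theorem~\ref{thm:main}, and fix three letters $0,1,2\in X$. For $\pi\in\Alt(X)$, let $b_\pi$ be the automorphism of $X^*$ that fixes the first level, has section $b_\pi$ at $0$, has the rooted automorphism $\pi$ as its section at $1$, and has trivial sections elsewhere. The map $\pi\mapsto b_\pi$ is a homomorphism. Let $M$ be generated by its image and the rooted copy of $\Alt(X)$. Then $M$ is perfect and $M\leqslant M\wr_X\Alt(X)$.

Choose $\rho\in\Alt(X)$ fixing $0$ and sending $1$ to $2$. In the notation of the proof of Proposition~\ref{prop:wreath}, we have $[b_\pi,\rho b_{\pi'}\rho^{-1}]=(b_{[\pi,\pi']})_{\{0\}}$. So $M$ contains $(b_\pi)_{\{0\}}$ for all $\pi$, and hence also $\pi_{\{1\}}$. Conjugating by rooted elements, we conclude that $M=M\wr_X\Alt(X)$. By Lemma~\ref{lem:csp}, the groups $M$ and $G$ have isomorphic profinite completions.

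Each generator of $M$ is a finite-state automorphism with at most two non-trivial sections on every level. Groups generated by such bounded automata are amenable, by a theorem of Bartholdi, V.~Kaimanovich and V.~Nekrashevych \cite{BKN10}.
\end{proof}

\subsection{Polynomial automorphisms and circuits}

\begin{cor}
Let $R$ be a commutative unital ring generated by $k$ elements, and let $n\geqslant10^7(k+2)$. There is a group of polynomial automorphisms of affine $n$-space over $R$ which has property~\textup{(T)} and contains $T_i(p)$ for every polynomial $p$ over $R$ in at most $n-3$ of the variables other than $x_i$.
\end{cor}
\begin{proof}
Let $A=R[y_1,\dots,y_n]$. Let $\cF$ consist of the constant $1$, the product, and the multiplications by the $k$ generators of $R$. Polynomial maps over $R$ are determined by their values at $(y_1,\dots,y_n)\in A^n$, so $\Gamma_n(A,\cF)$ is a group of polynomial automorphisms. Apply Theorem~\ref{thm:criterion} and Lemma~\ref{lem:terms}.
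\end{proof}

\subsubsection*{Random reversible circuits}

Consider the following random walk on $\Alt(\F_2^{\,n})$, for $n\geqslant4$. At each step we choose three of the $n$ bits uniformly at random, and apply to them a uniformly random permutation of $\F_2^{\,3}$. The study of such random circuits was initiated by W.~T.~Gowers \cite{Gow96}. The best lower bound on the spectral gap of this walk that we know of is of order $n^{-3}$ \cite{CHHLMT24}.

\begin{cor}
There is $c>0$ such that, for all $n\geqslant4$, the spectral gap of this random walk lies between $c/n$ and $3/n$.
\end{cor}
\begin{proof}
Let $A=\F_2$ and $\cF=\{1,xy\}$. By Theorem~\ref{thm:toffoli} the walk is irreducible and, for $n\geqslant16$, we have $\Gamma_n=\Alt(\F_2^{\,n})$. For a triple $\tau$, let $\Pi_\tau$ be the projection given by averaging over the permutations of the three bits in $\tau$. The Markov operator of the walk is $P=\frac1N\sum_\tau\Pi_\tau\geqslant0$.

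If $g$ acts only on the bits in $\tau$, then $(1-g)^*(1-g)\leqslant4(1-\Pi_\tau)$. We apply this to $E_{ij}$ and to the two gates on $\tau=(i,j,k)$, and average over $\tau$. This gives
\[
 \frac{\Delta_n}{n(n-1)}+Y\leqslant12\,(1-P).
\]
By Theorem~\ref{thm:criterion}, the gap is at least $1/(24\cdot10^5\,n)$ for $n\geqslant2\cdot10^7$. For each of the finitely many remaining $n$ it is positive.

For the upper bound, take the function $\zeta(x)=(-1)^{x_1}$ in the permutation representation on $\F_2^{\,n}$. It is annihilated by $\Pi_\tau$ if $1$ occurs in $\tau$, and fixed otherwise. Hence $P\zeta=(1-3/n)\zeta$.
\end{proof}

\end{document}
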